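# Optimal Tree Decompositions for Cut-based Problems in Nearly-linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a nearly-linear time algorithm that takes an undirected capacitated graph and outputs a random tree on the same vertices. The graph always embeds into the tree, and the expected tree embeds back into the graph with congestion $O(\log n)$. This is the optimal quality, which Räcke achieved in polynomial time. The best previous nearly-linear time constructions lose $O(\log^2 n\log\log n)$ for cuts and $O(\log^3 n\log\log n)$ for multicommodity flows.

It follows that every cut-based minimization problem reduces to its tree instances in nearly-linear time with a loss of $O(\log n)$. In the same time we find poly-logarithmically many hierarchical decompositions whose average approximates all cuts at once within $O(\log n)$. As applications, we obtain nearly-linear time $O(\log n)$-approximations for generalized sparsest cut and for minimum bisection.

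The trees come from rounding a diffusion process on the graph. An entropy argument bounds their cost, and a crude cut approximator keeps the number of multiplicative weights iterations poly-logarithmic.

## 1 Introduction

Many partitioning problems are much easier on trees than on general graphs. Mądry [16] turned this into a general method for designing fast approximation algorithms. He calls a problem *cut-based* if each instance $P$, on an undirected graph $G=(V,E,u)$, asks for a cut attaining

$$\min_{\emptyset\ne S\subset V}u(S)f_P(S).\qquad(1)$$

Here $u(S)$ is the capacity of the cut, and $f_P\ge0$ does not depend on $G$.

We use two examples. In *generalized sparsest cut*, $f_P(S)$ is the inverse of the demand separated by $S$. In *minimum bisection*, $f_P(S)$ is $1$ if $|S|=\lfloor n/2\rfloor$ and is infinite otherwise.

The method replaces $G$ by a few trees and solves the problem on those. Its usefulness depends on how much the trees distort cuts and how long they take to find. We show that optimal distortion is attainable in nearly-linear time.

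### 1.1 Previous Work on Tree Decompositions

Räcke [19] proved that a single tree, whose leaves are the vertices of $G$, captures the cuts and flows of $G$ up to a poly-logarithmic factor. He later showed that a convex combination of trees achieves $O(\log n)$, and deduced an $O(\log n)$-approximation for minimum bisection [20]. His algorithm makes $\widetilde O(m)$ calls to the metric embedding of Fakcharoenphol, Rao, and Talwar [5]. Hajiaghayi [11] recently obtained the same quality with spanning trees of $G$, also in polynomial time.

### 1.2 Fast Constructions

Mądry [16] obtained quality $\widetilde O(\log n)$ in $\widetilde O(m^2)$ time. His main theorem trades quality for speed: for every integer $k\ge1$, it gives trees that preserve cuts within $\log^{(1+o(1))k}n$ in time $\widetilde O(m+2^kn^{1+1/(2^k-1)})$.

Räcke, Shah, and Täubig [21] built a single tree of quality $O(\log^4n)$, and Peng [18] made their construction run in nearly-linear time. Henzinger, Münk, and Räcke [12] and Agassy, Dorfman, and Kaplan [1] improved the quality to $O(\log^2n\log\log n)$ for cuts, with one more logarithm for multicommodity flows. Vaughn [26] gave a fast implementation with the same quality. These are the best bounds we know of in nearly-linear time, for one tree or for a distribution.

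More is known for particular problems. Uniform sparsest cut has a nearly-linear time $O(\log n)$-approximation [17, 18]. Multicommodity flow with $k$ commodities has an $O_\varepsilon(1)$-approximation in $(m+k)^{1+\varepsilon}$ time [10]. In polynomial time, generalized sparsest cut can be approximated within $O(\sqrt{\log n}\log\log n)$ [3].

### 1.3 Our Contribution

We remove the trade-off from Mądry's theorem. In $\widetilde O(m)$ time we sample from a distribution over trees on $V$ whose quality is $O(\log n)$, for both cuts and multicommodity flows (Theorem 3.2). For flows this is optimal regardless of running time.

| Construction | Cuts | Flows | Time |
|---|---|---|---|
| Räcke [20] | $O(\log n)$ | $O(\log n)$ | polynomial |
| Mądry [16] | $\widetilde O(\log n)$ | $\widetilde O(\log n)$ | $\widetilde O(m^2)$ |
| Mądry [16], $k\ge1$ | $\log^{(1+o(1))k}n$ | – | $\widetilde O(m+2^kn^{1+1/(2^k-1)})$ |
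| [21, 18], one tree | $O(\log^4n)$ | $O(\log^4n)$ | $\widetilde O(m)$ |
| [12, 1, 26], one tree | $O(\log^2n\log\log n)$ | $O(\log^3n\log\log n)$ | $\widetilde O(m)$ |
| **this paper** | $O(\log n)$ | $O(\log n)$ | $\widetilde O(m)$ |

Figure 1: Quality and running time for a graph with $n$ vertices and $m$ edges.

We also compute poly-logarithmically many hierarchies whose average preserves *every* cut within $O(\log n)$ (Theorem 3.3). This gives a congestion approximator of quality $O(\log n)$ in nearly-linear time. For minimum bisection, we reach the ratio of [20] in nearly-linear time and with exact balance.

We do not improve the bounds for a single tree. Our trees need not be subgraphs of $G$, and their embeddings into $G$ are shown to exist but are not output. The running time hides a large power of $\log(nU)$, where $U$ is the largest capacity.

### 1.4 Overview of Our Techniques

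As in [20], multiplicative weights reduces our task to the following one: given edge lengths, find a random tree whose routing in $G$ has length $O(\log n)$ times the volume of $G$. The number of iterations depends on the *width*, which is the largest congestion that one answer can cause. We need poly-logarithmic width while losing only a constant factor in length.

First, we run a diffusion from every vertex at geometrically growing time scales. At each scale, every vertex draws a label from its distribution by correlated sampling, in the spirit of Kleinberg and Tardos [14]. The probability of cutting an edge and the distance from a vertex to its label are both governed by the square root of the entropy gained at that scale. Their product therefore telescopes to $O(\log n)$. The resulting routing also has a small *second moment* of congestion, so overloaded edges carry very little of its length.

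Second, we use a crude, poly-logarithmic cut approximator. Cutting a few more edges guarantees that the tree never sends too much across any of its cuts. We can then remove the flow from the overloaded edges and charge it to those cuts, which become additional constraints for multiplicative weights. The crude quality affects only the running time.

Several ingredients have precedents. Entropy increments bound gradients of random walk distributions in [4], and heat kernel entropy bounds the length of electrical flows in [9]. Goranci et al. [6] combine electrical flows, $\ell_1$ sketches, and multiplicative weights for oblivious routing, using about $\sqrt m$ iterations. Charging a residual to a crude approximator follows Sherman [23]. Our label sampler adapts precision sampling [2], and the geometric series in section 5.3 is Rubio de Francia's iteration [22].

### 1.5 Outline of the Paper

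Section 2 fixes notation and lists the results we use. Section 3 states the main theorems, and section 4 applies them. Section 5 constructs the underlying random hierarchy. Section 6 derives the main theorems from it. Two supporting lemmas are proved in the appendices.

## 2 Preliminaries

Throughout, $G=(V,E,u)$ is a connected simple graph with $n\ge2$ vertices, $m$ edges, and integer capacities in $[1,U]$. Put $N=nU$. In running times, $\widetilde O$ hides powers of $\log N$. *With high probability* means with probability at least $1-N^{-c}$, for any desired constant $c$. Operations on real numbers, including drawing random reals, have unit cost.

A cut is a set $\emptyset\ne S\subset V$. Its boundary edges form $E(S)$, its capacity is $u(S)$, and its indicator is $\mathbf 1_S$. The *volume* of $\ell:E\to\mathbb R_{\ge0}$ is $\mathrm{vol}(\ell)=\sum_eu(e)\ell(e)$.

### 2.1 Demands, Metrics, and Embeddings

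A *demand* $D$ assigns nonnegative weights to ordered pairs of vertices. We write $D(S)$ for the total weight of pairs with exactly one member in $S$. For a metric $d$ on $V$, with zero distances allowed, let

$$\langle D,d\rangle=\sum_{v,w}D(v,w)\,d(v,w).$$

A capacitated graph on $V$ is viewed as a demand with one pair per edge. It is *$\alpha$-embeddable* into another graph if this demand can be routed there with congestion $\alpha$. It is *embeddable* if this holds with $\alpha=1$. Linear programming duality gives the following.

**Fact 2.1.** *A demand $D$ can be routed in $G$ with total flow at most $\lambda(e)$ on each edge $e$ if and only if $\langle D,d\rangle\le\sum_e\lambda(e)d(e)$ for every metric $d$.*

### 2.2 Hierarchies and a Crude Family of Cuts

A *hierarchy* $H$ is a sequence of successively coarser partitions of $V$. It starts with the singletons at level $0$ and ends when it first reaches $\{V\}$. The parts are called *clusters*. They form a rooted tree, in which the edge from a cluster $C$ to its parent has capacity $u(C)$.

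Let $u_H(S)$ be the least capacity of a set of tree edges separating the leaves in $S$ from the other leaves. Color the nodes $1$ or $0$ according to such a separation, and let $\epsilon_C$ be the color of $C$ minus that of its parent. Then

$$\mathbf 1_S=\text{const}+\sum_C\epsilon_C\mathbf 1_C,\qquad\epsilon_C\in\{0,\pm1\},\qquad\sum_C|\epsilon_C|u(C)=u_H(S).\qquad(2)$$

In particular, $u(S)\le u_H(S)$.

**Theorem 2.2** ([21, 18]). *If $U=n^{O(1)}$, one can find in $\widetilde O(m)$ time a hierarchy $H$ of depth $O(\log n)$ such that, with high probability, $u_H(S)\le O(\log^4n)\,u(S)$ for all cuts $S$.*

We use this theorem in the following form, which holds for every $U$ and is derived in Appendix A.

**Lemma 2.3.** *There is a parameter $\kappa=\log^{O(1)}N$, with $\kappa\ge\log_2N$, for which the following holds. In $\widetilde O(m)$ time we can find a list $\mathcal A$ of cuts, with each vertex in at most $\kappa$ of them, such that with high probability:*

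*(i) Every cut $S$ satisfies $\mathbf 1_S=\mathrm{const}+\sum_{A\in\mathcal A}\epsilon_A\mathbf 1_A$ for some $\epsilon_A\in\{0,\pm1\}$ with $\sum_A|\epsilon_A|u(A)\le\kappa\,u(S)$.*

*(ii) For every metric $d$ there are numbers $y_d(A)\ge0$ with $\sum_Ay_d(A)u(A)\le\kappa\langle G,d\rangle$, such that every function that is $1$-Lipschitz for $d$ equals $\mathrm{const}+\sum_Aa_A\mathbf 1_A$ for some $|a_A|\le y_d(A)$.*

We fix this list and put $K=4\kappa^4$. Applying (ii) to the functions $d(\cdot,w)$ shows that every demand satisfies

$$\langle D,d\rangle\le\sum_Ay_d(A)D(A).\qquad(3)$$

### 2.3 Linear Systems and Sketches

**Theorem 2.4** ([24]). *Let $B$ be positive definite, symmetric, and diagonally dominant, with $O(m)$ nonzero entries. Suppose that $\|B\|$, $\|B^{-1}\|$, and $\|b\|$ are at most $N^{O(1)}$. For any constant $c$, one can compute $B^{-1}b$ to additive error $N^{-c}$ in $\widetilde O(m)$ time, with high probability.*

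**Theorem 2.5** ([13]). *Fix a vector $a$, and draw $O(\log N)$ vectors $z$ with independent standard Cauchy entries. With high probability, the median of the values $|\langle a,z\rangle|$ lies between $\frac23\|a\|_1$ and $\frac43\|a\|_1$.*

## 3 Tree Decompositions of Optimal Quality

We use the notion of decomposition from [16], specialized to trees.

**Definition 3.1.** *An $\alpha$-decomposition of $G$ into trees is a distribution over capacitated trees $T$ on the vertex set $V$ such that $G$ is embeddable into each $T$, and the demand $\mathbb E[T]$ is $\alpha$-embeddable into $G$.*

This is an $(\alpha,\mathcal G_V[1])$-decomposition in the notation of [16]. It implies that every cut $S$ has $u(S)\le u_T(S)$ and $\mathbb E\,u_T(S)\le\alpha\,u(S)$. Our main result is the following.

**Theorem 3.2.** *There is a randomized algorithm that runs in $\widetilde O(m)$ time and outputs a tree whose distribution is an $O(\log n)$-decomposition of $G$ into trees.*

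The constant in $O(\log n)$ is absolute, so the quality does not depend on $U$. Section 4.1 explains why it is optimal.

A sample from Theorem 3.2 is likely to preserve any one cut fixed in advance. With hierarchies, a small sample preserves all cuts together.

**Theorem 3.3.** *In $\widetilde O(m)$ time we can find $t=\log^{O(1)}N$ hierarchies $H_1,\dots,H_t$ of depth $O(\log N)$ such that, with high probability, every cut $S$ satisfies*

$$u(S)\le\min_ju_{H_j}(S)\le\frac1t\sum_ju_{H_j}(S)\le O(\log n)\,u(S).$$

**Corollary 3.4.** *The $\widetilde O(n)$ clusters of these hierarchies form an $O(\log n)$-congestion approximator. That is, suppose $b\in\mathbb R^V$ sums to zero and $|b(C)|\le u(C)$ for all these clusters. Then some single-commodity flow with net outflows $b$ has congestion $O(\log n)$.*

*Proof:* By (2), $|b(S)|\le u_{H_j}(S)$ for all $S$ and $j$. Apply Theorem 3.3 and the max-flow min-cut theorem. ∎

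### 3.1 Heights and Mixing Demands

Both theorems come from one random hierarchy, which we describe through *heights* $h:E\to[1,N^{O(1)}]$. The level-$i$ clusters are the connected components of $(V,\{e:h(e)<2^i\})$. For $i\ge1$, let

$$\beta_i(v)=\sum_{e\ni v:\ h(e)\ge2^{i-1}}u(e),\qquad\beta_i(C)=\sum_{v\in C}\beta_i(v).$$

The *mixing demand* $D_h$ is a sum over all $i\ge1$ and all level-$i$ clusters $C$ with $\beta_i(C)>0$. Such a cluster contributes

$$\beta_i(v)\beta_i(w)/\beta_i(C)\qquad(4)$$

to each ordered pair $v,w\in C$. Product demands of this kind go back to [19]. We will see that routing $D_h$ suffices to route the tree.

We say that a distribution is *efficiently samplable* if we can sample it in $\widetilde O(m)$ time up to total variation distance $N^{-c}$, for any constant $c$.

**Theorem 3.5.** *In $\widetilde O(m)$ time we can construct, with high probability, an efficiently samplable distribution over heights $h$ such that:*

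*(a) $\mathbb E\langle D_h,d\rangle\le O(\log n)\langle G,d\rangle$ for every metric $d$;*

*(b) every $h$ in its support has $D_h(A)\le16K\,u(A)$ for all $A\in\mathcal A$.*

## 4 Applications

We begin with the general reduction. It replaces the loss $\log^{(1+o(1))k}n$ in [16, Theorem 4.1] by $O(\log n)$.

**Theorem 4.1.** *In $\widetilde O(m)$ time we can find $O(\log N)$ trees $T_j$ on $V$ such that, for any fixed instance of any cut-based problem, the following holds with high probability. If $S_j$ is an $\alpha$-approximate solution on $T_j$ for each $j$, then some $S_j$ is an $O(\alpha\log n)$-approximate solution on $G$.*

*Proof:* Take independent samples from Theorem 3.2, and let $S^*$ attain (1). By Markov's inequality, each sample has $u_{T_j}(S^*)\le O(\log n)u(S^*)$ with probability at least $1/2$. For such a sample,

$$u(S_j)f_P(S_j)\le u_{T_j}(S_j)f_P(S_j)\le\alpha\,u_{T_j}(S^*)f_P(S^*)\le O(\alpha\log n)\,u(S^*)f_P(S^*).\qquad∎$$

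The same proof covers partitions into several parts, since the capacity of a partition is half the sum of the capacities of its parts.

### 4.1 Generalized Sparsest Cut Problem

Let $D$ be a demand on $k\ge1$ pairs of distinct vertices. Let $\theta^*$ be the largest $\theta$ for which $\theta D$ is routable in $G$ with congestion $1$. Every cut has sparsity $u(S)/D(S)\ge\theta^*$.

**Theorem 4.2.** *In $\widetilde O(m+k)$ time we can find, with high probability, a cut of sparsity $O(\log n)\,\theta^*$. This approximates both the generalized sparsest cut and the value $\theta^*$ within $O(\log n)$.*

*Proof:* By duality, some metric $d$ has $\langle G,d\rangle=\theta^*\langle D,d\rangle>0$. Sample $T$ from Theorem 3.2. Each edge $f$ of $T$ defines a cut $S_f$, and $u(S_f)\le u_T(f)$. Let $\phi_T$ be the least sparsity of these cuts. The triangle inequality along tree paths gives

$$\langle D,d\rangle\le\sum_fD(S_f)d(f)\le\langle T,d\rangle/\phi_T.$$

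Hence $\mathbb E\,\phi_T\le O(\log n)\,\theta^*$. All values $u(S_f)$ and $D(S_f)$ can be computed in $\widetilde O(m+k)$ time [16, Lemma 4.2]. Return the best cut from $O(\log N)$ samples. ∎

This proof shows that an $\alpha$-decomposition into trees bounds the flow-cut gap by $\alpha$. That gap is $\Omega(\log n)$ on bounded-degree expanders [15], so the quality in Theorem 3.2 is optimal up to a constant.

### 4.2 Minimum Bisection Problem

**Theorem 4.3.** *In $\widetilde O(m)$ time we can find, with high probability, an $O(\log n)$-approximate minimum bisection.*

*Proof:* By Theorem 3.3, it suffices to minimize $u_H(S)$ over $|S|=\lfloor n/2\rfloor$ within a factor $2$, for a hierarchy $H$ of depth $O(\log N)$.

The usual dynamic program keeps a table for each node and each of its two colors. Entry $k$ is the least cost of a coloring of the subtree in which $k$ leaves have color $1$. After accounting for their parent edges, the children's tables are merged by $(\min,+)$-convolutions. If we merge in balanced binary order, every chain of convolutions has length at most $\delta=O(\log^2N)$, and the total size of all tables is $\widetilde O(n)$.

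Before each convolution, round the finite nonzero entries up to powers of $1+1/(2\delta)$. This loses a factor less than $2$ overall. These entries lie in $[1,N^{O(1)}]$, so each rounded table has $\widetilde O(1)$ distinct values. One fast Fourier transform for each pair of values then computes the convolution in nearly-linear time. We recover the coloring by scanning the stored tables from the root down. ∎

## 5 Proof of Theorem 3.5

In sections 5.1–5.3 we fix lengths $\ell:E\to[1,\infty)$ with $W:=\mathrm{vol}(\ell)\le N^{O(1)}$ and construct random heights suited to them. Section 5.4 chooses the lengths.

### 5.1 A Diffusion and Its Entropy

Define conductances, vertex masses, and a number of scales by

$$c(e)=\frac{u(e)}{\ell(e)},\qquad\mu(v)=\sum_{e\ni v}u(e)\ell(e),\qquad\Lambda=\lceil2\log_2(2W)\rceil.$$

Then $\mu(v)\ge1$ and $\sum_v\mu(v)=2W$, so $\log_2n\le\Lambda=O(\log N)$. Write $\|\rho\|^2=\sum_v\mu(v)\rho(v)^2$.

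Let $M=\mathrm{diag}(\mu)$, and let $L$ be the Laplacian with conductances $c$. Set

$$P_0=I,\qquad P_i=(M+4^iL)^{-1}MP_{i-1},\qquad k_i=P_iM^{-1}.$$

Each factor $(M+4^iL)^{-1}M$ is a stochastic matrix, and its entries are positive because $G$ is connected. The identity

$$M^{1/2}k_iM^{1/2}=\prod_{j=1}^i\big(I+4^jM^{-1/2}LM^{-1/2}\big)^{-1}\qquad(5)$$

shows that $k_i$ is symmetric. Hence, for each $v$,

$$M\big(k_{i-1}(v,\cdot)-k_i(v,\cdot)\big)=4^iL\,k_i(v,\cdot).\qquad(6)$$

The diffusion has mixed after $\Lambda$ scales. Indeed, every simple path has resistance $\sum 1/c(e)\le W$. So if $\sum_v\mu(v)\varphi(v)=0$, then

$$\|\varphi\|^2\le2W(\max\varphi-\min\varphi)^2\le2W^2\,\varphi^{\top}L\varphi.$$

With (5) and $\mu\ge1$, this gives $|k_i(v,x)-1/(2W)|\le2W^2/4^i$. Therefore

$$P_i(v,x)\ge\mu(x)/(4W)\qquad\text{for }i>\Lambda.\qquad(7)$$

For an edge $e=(w,w')$, write $\nabla_e\varphi=\varphi(w)-\varphi(w')$. For $\rho:V\to\mathbb R_{\ge0}$, define

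$$\Gamma_i[\rho](e)=\sum_v\mu(v)\rho(v)\,|\nabla_ek_i(v,\cdot)|=\sum_v\rho(v)\,|P_i(w,v)-P_i(w',v)|.$$

This is linear in $\rho$, and $\Gamma_i[1](e)=\|P_i(w,\cdot)-P_i(w',\cdot)\|_1$. Given a metric $d$, let $R_i(v)=\sum_xP_i(v,x)d(v,x)$.

**Lemma 5.1.** *There are numbers $\Delta_i\ge0$ with $\sum_{i\ge1}\Delta_i\le2W\ln n$ such that, for all $i\ge1$, all $\rho\ge0$, and all metrics $d$:*

*(a) $\sum_ec(e)\,\Gamma_i[1](e)^2\le4^{-i}\Delta_i$;*

*(b) $\sum_ec(e)\,\Gamma_i[\rho](e)^2\le4^{-i}\|\rho\|^2\ln(2W)$;*

*(c) $\sum_eu(e)\,\Gamma_i[\rho](e)\le2^{-i}\sqrt{\Delta_i}\,\|\rho\|$;*

*(d) $\sum_v\mu(v)\rho(v)R_i(v)\le\sum_{j=1}^i4^j\sum_ec(e)\,\Gamma_j[\rho](e)\,d(e)$.*

*Proof:* Let

$$J_i(v,e)=\nabla_ek_i(v,\cdot)\cdot\nabla_e\ln k_i(v,\cdot)\ge0,\qquad F_i(v)=\sum_x\mu(x)k_i(v,x)\ln k_i(v,x).$$

Convexity of $z\ln z$ and (6) give

$$F_{i-1}(v)-F_i(v)\ge\sum_x\mu(x)\big(k_{i-1}(v,x)-k_i(v,x)\big)\big(1+\ln k_i(v,x)\big)=4^i\sum_ec(e)J_i(v,e).$$

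We have $F_0(v)=-\ln\mu(v)$, and $F_i(v)\ge-\ln(2W)$ by Jensen's inequality. Thus

$$\sum_{i\ge1}4^i\sum_ec(e)J_i(v,e)\le\ln\frac{2W}{\mu(v)}\le\ln(2W).\qquad(8)$$

Define $\Delta_i=4^i\sum_{v,e}\mu(v)c(e)J_i(v,e)$. The distribution $\mu/(2W)$ has entropy at most $\ln n$, so (8) gives $\sum_i\Delta_i\le2W\ln n$.

For $e=(w,w')$, let $\bar k_i(v,e)=\frac12(k_i(v,w)+k_i(v,w'))$. The logarithmic mean of two numbers is at most their arithmetic mean, and $P_i$ is stochastic. Hence

$$|\nabla_ek_i(v,\cdot)|^2\le\bar k_i(v,e)J_i(v,e),\qquad\sum_v\mu(v)\bar k_i(v,e)=1,\qquad\sum_eu(e)\ell(e)\bar k_i(v,e)=\tfrac12.$$

Cauchy–Schwarz over $v$ gives $\Gamma_i[\rho](e)^2\le\sum_v\mu(v)\rho(v)^2J_i(v,e)$. This proves (a), and with (8) it proves (b).

For (c), write $u=\sqrt c\cdot\sqrt{u\ell}$ and apply Cauchy–Schwarz over pairs $(v,e)$:

$$\sum_eu(e)\Gamma_i[\rho](e)\le\Big(\sum_{v,e}\mu(v)c(e)J_i(v,e)\Big)^{1/2}\Big(\sum_{v,e}\mu(v)\rho(v)^2u(e)\ell(e)\bar k_i(v,e)\Big)^{1/2}\le2^{-i}\sqrt{\Delta_i}\,\|\rho\|.$$

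For (d), take the inner product of (6) with $d(v,\cdot)$. Since $|\nabla_ed(v,\cdot)|\le d(e)$,

$$R_j(v)-R_{j-1}(v)\le4^j\sum_ec(e)\,|\nabla_ek_j(v,\cdot)|\,d(e).$$

Sum over $j\le i$, using $R_0=0$, and then over $v$ with weights $\mu(v)\rho(v)$. ∎

**Computation.** We never form $P_i$. For $i=O(\Lambda)$, Theorem 2.4 lets us apply it to a polynomially bounded vector in $\widetilde O(m)$ time, to any inverse-polynomial accuracy. The errors of the successive solves only add up, because the factors are stochastic.

The number $\Gamma_i[\rho](e)$ is the $\ell_1$ norm of the difference of two rows of $P_i\,\mathrm{diag}(\rho)$. We apply this matrix to $O(\log N)$ Cauchy vectors, whose entries are polynomially bounded with high probability. For $\rho\le N^{O(1)}$, Theorem 2.5 then gives estimates for all edges at once, satisfying

$$\Gamma_i[\rho](e)\le\widetilde\Gamma_i[\rho](e)\le2\,\Gamma_i[\rho](e)+\zeta,\qquad(9)$$

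where $\zeta$ is any desired inverse polynomial in $N$.

### 5.2 From the Diffusion to Random Heights

We need a correlated sampler that accesses $P_i$ only through matrix-vector products. Put $\eta=2^{-\Lambda}$. The next lemma is proved in Appendix B.

**Lemma 5.2.** *There is a random map $\chi$ from probability vectors on $V$ to $V$ such that, for all $p$, $q$, and $x$,*

$$\Pr[\chi(p)=x]\le2p_x,\qquad\Pr[\chi(p)\ne\chi(q)]\le3\|p-q\|_1+2\eta.$$

*For $i\le\Lambda$, the tuple $(\chi(P_i(v,\cdot)))_{v\in V}$ is efficiently samplable.*

For $1\le i\le\Lambda$, take an independent copy of $\chi$ and define the *label* $\chi_i(v)=\chi(P_i(v,\cdot))$. For each $i>\Lambda$, independently draw one vertex from $\mu/(2W)$ and make it the label $\chi_i(v)$ of every $v$. These last labels are used only in the analysis. By Lemma 5.2 and (7),

$$\mathbb E\,d(v,\chi_i(v))\le2R_i(v)\qquad\text{for all }i\ge1.\qquad(10)$$

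Say that $\chi_j$ *separates* an edge if it gives the endpoints different labels. The initial heights are

$$h_0(e)=\max\big(\{\ell(e)\}\cup\{2^j:\chi_j\text{ separates }e\}\big)\le2^\Lambda.$$

We will later raise them to some $h\ge h_0$, and we split $D_h=D^0+D^1$ accordingly. Let $\beta_i^0\le\beta_i$ be defined like $\beta_i$, but from $h_0$. The demand $D^0$ is obtained by replacing (4) with $\beta_i^0(v)\beta_i^0(w)/\beta_i(C)$, while keeping the clusters of $h$. The remainder $D^1$ is nonnegative.

**Lemma 5.3.** *We have $\mathbb E\,\mathrm{vol}(h_0)=O(W\Lambda)$. In $\widetilde O(m)$ time we can compute, with high probability, loads $\lambda:E\to\mathbb R_{\ge0}$ such that*

$$\sum_e\ell(e)\lambda(e)=O(W\log n),\qquad\sum_e\frac{\ell(e)\lambda(e)^2}{u(e)}=O(W\Lambda^3).$$

*Moreover, for any heights $h\ge h_0$, which may depend on the labels, the demand $\mathbb ED^0$ can be routed in $G$ with at most $\lambda(e)$ flow on each edge $e$.*

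*Proof:* **Separation probabilities.** Using (9), compute numbers $\sigma_j(e)$ for $1\le j\le\Lambda$ with

$$3\Gamma_j[1](e)+2\eta\le\sigma_j(e)\le6\Gamma_j[1](e)+3\eta.$$

Set $\sigma_j=0$ for all other $j$. Then $\sigma_j(e)$ bounds the probability that $\chi_j$ separates $e$. Lemma 5.1(a) and $\sum_ec(e)\le W$ give

$$\sum_j4^j\sum_ec(e)\sigma_j(e)^2=O(W\log n).\qquad(11)$$

By Cauchy–Schwarz and (11),

$$\mathbb E\,\mathrm{vol}(h_0)\le W+\sum_{j,e}2^ju(e)\sigma_j(e)\le W+\sqrt{\Lambda W}\cdot O(\sqrt{W\log n})=O(W\Lambda).$$

For $1\le i\le\Lambda+1$, put

$$s_i(e)=\mathbf 1[\ell(e)\ge2^{i-1}]+\sum_{j\ge i-1}\sigma_j(e),\qquad\rho_i(v)=\frac{2^i}{\mu(v)}\sum_{e\ni v}u(e)s_i(e).$$

Set $\rho_i=0$ for all other $i$. Cauchy–Schwarz at each vertex gives $\|\rho_i\|^2\le2\cdot4^i\sum_ec(e)s_i(e)^2$. We will twice use Young's convolution inequality in the form

$$\sum_i\Big(\sum_{j\ge i-2}2^{i-j}a_j\Big)^2\le64\sum_ja_j^2.\qquad(12)$$

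With $a_j=2^j\sigma_j(e)$, it gives $\sum_i4^is_i(e)^2=O\big(\ell(e)^2+\sum_j4^j\sigma_j(e)^2\big)$. Since $\sum_ec(e)\ell(e)^2=W$, equation (11) yields $\sum_i\|\rho_i\|^2=O(W\log n)$.

For $1\le j\le\Lambda+3$, define $\bar\rho_j=\sum_{i\ge j-2}2^{j-i}\rho_i$. The triangle inequality and (12) give

$$\sum_j\|\bar\rho_j\|^2=O(W\log n).\qquad(13)$$

**The routing.** Fix a metric $d$. Only the levels $i\le\Lambda+1$ contribute to $D^0$, so fix such a level. Call an incidence $(v,e)$, with $v\in e$, *active* if $h_0(e)\ge2^{i-1}$. Assign it one *cause*. The cause is $0$ if $\ell(e)\ge2^{i-1}$. Otherwise it is an index $j\ge i-1$ such that $\chi_j$ separates $e$. Let

$$\psi(v,e)=\sum_{r\in\{i,i+1,i+2\},\ r\ne\text{cause of }(v,e)}d(v,\chi_r(v)).$$

Since $h\ge h_0$, the labelings $\chi_i,\chi_{i+1},\chi_{i+2}$ are constant on every level-$i$ cluster. Consider two active incidences $(v,e)$ and $(v',e')$ with $v$ and $v'$ in the same cluster. One of the three indices differs from both causes. Passing through the common label with that index gives

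$$d(v,v')\le\psi(v,e)+\psi(v',e').$$

As $\beta_i^0(C)\le\beta_i(C)$, level $i$ contributes at most $2\sum_{(v,e)\text{ active}}u(e)\psi(v,e)$ to $\langle D^0,d\rangle$.

The cause can equal $j\ge1$ only if $\chi_j$ separates $e$. That event is independent of $\chi_r$ for $r\ne j$. Summing over the possible causes and using (10), we get

$$\mathbb E\big[\mathbf 1[(v,e)\text{ active}]\,\psi(v,e)\big]\le2s_i(e)\sum_{r=i}^{i+2}R_r(v).$$

Now sum over the levels and apply Lemma 5.1(d):

$$\mathbb E\langle D^0,d\rangle\le4\sum_i2^{-i}\sum_{r=i}^{i+2}\sum_v\mu(v)\rho_i(v)R_r(v)\le\sum_e\lambda^*(e)d(e),$$

where

$$\lambda^*(e)=12\,c(e)\sum_{j=1}^{\Lambda+3}2^j\,\Gamma_j[\bar\rho_j](e).$$

The loads $\lambda^*$ do not depend on $d$. By Fact 2.1, they suffice to route $\mathbb ED^0$.

**The two moments.** Lemma 5.1(c), Cauchy–Schwarz, and (13) give

$$\sum_e\ell(e)\lambda^*(e)\le12\sum_j\sqrt{\Delta_j}\,\|\bar\rho_j\|=O(W\log n).$$

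The triangle inequality, Lemma 5.1(b), and (13) give

$$\Big(\sum_e\frac{\lambda^*(e)^2}{c(e)}\Big)^{1/2}\le12\sqrt{\ln(2W)}\sum_j\|\bar\rho_j\|=O\big(\sqrt{W\Lambda^3}\big).$$

The functions $\bar\rho_j$ are explicit and polynomially bounded. So (9) yields loads $\lambda$ with $\lambda^*\le\lambda\le2\lambda^*+1$. These satisfy the same two bounds, because $u\ge1$. ∎

### 5.3 Limiting the Demand Across the Crude Cuts

We now raise the heights so that the mixing demand never overloads a cut of $\mathcal A$. For $f:E\to\mathbb R_{\ge0}$, define

$$\mathrm{vol}_f(A)=\sum_{v\in A}\sum_{e\ni v}u(e)f(e),\qquad(Qf)(e)=\sum_{A\in\mathcal A:\ e\in E(A)}\frac{\mathrm{vol}_f(A)}{K\,u(A)}.$$

The operator $Q$ is linear and monotone, and it can be applied in $\widetilde O(m)$ time. Each vertex lies in at most $\kappa$ cuts of $\mathcal A$, so

$$\mathrm{vol}(Qf)=\frac1K\sum_A\mathrm{vol}_f(A)\le\frac{\mathrm{vol}(f)}{2\kappa^3}.$$

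Choose $r=O(\log N)$ large enough that $\mathrm{vol}(Q^{r+1}h_0)\le1$ always holds. Our final heights are

$$h=\max\{h_0,g\},\qquad\text{where }g=\sum_{j=1}^rQ^jh_0.$$

We have $\mathrm{vol}(g)\le\mathrm{vol}(h_0)/\kappa^3$. In particular, $h$ is polynomially bounded. It is also efficiently samplable.

**Lemma 5.4.** *For every outcome of the labels:*

*(a) $D_h(A)\le16K\,u(A)$ for all $A\in\mathcal A$.*

*(b) If numbers $\pi(A)\ge0$ satisfy $\pi(A)\le\ell(e)$ for all $e\in E(A)$, then $\sum_A\pi(A)D^1(A)\le32\,\mathrm{vol}(h_0)/\kappa^2$.*

*Proof:* Since $u\ge1$, we have $Q^{r+1}h_0\le1$ on every edge. Thus

$$Qh\le Q(h_0+g)=g+Q^{r+1}h_0\le2h.$$

So every edge of $E(A)$ has height at least $\tau:=\mathrm{vol}_h(A)/(2Ku(A))$. A level-$i$ cluster is connected by edges of height less than $2^i$. It can therefore meet both sides of $A$ only if $2^i>\tau$. Each such level contributes at most $2\beta_i(A)\le2^{2-i}\mathrm{vol}_h(A)$ to $D_h(A)$. The sum over these levels is at most $8\,\mathrm{vol}_h(A)/\tau=16Ku(A)$, which proves (a).

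For (b), the total weight of $D^1$ at level $i$ is

$$\sum_C\frac{\beta_i(C)^2-\beta_i^0(C)^2}{\beta_i(C)}\le2\big(\beta_i(V)-\beta_i^0(V)\big)\le4\sum_{e:\ g(e)\ge2^{i-1}}u(e).$$

Two vertices of a level-$i$ cluster are separated by at most $2\kappa$ cuts of $\mathcal A$. Each such cut $A$ has a boundary edge $e$ with $\pi(A)\le\ell(e)\le h(e)<2^i$. Hence

$$\sum_A\pi(A)D^1(A)\le8\kappa\sum_eu(e)\sum_{i:\ 2^{i-1}\le g(e)}2^i\le32\kappa\,\mathrm{vol}(g)\le32\,\mathrm{vol}(h_0)/\kappa^2.\qquad∎$$

### 5.4 Multiplicative Weights with Small Width

We keep one constraint for each edge and one for each cut of $\mathcal A$. The following lemma implements one iteration, with width $\omega=34\kappa K=\log^{O(1)}N$.

**Lemma 5.5.** *Let $p$ be a probability vector on $E\cup\mathcal A$. In $\widetilde O(m)$ time we can find, with high probability, an efficiently samplable distribution over heights satisfying Theorem 3.5(b), and a vector $x:E\cup\mathcal A\to[0,\omega]$, such that:*

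*(i) $\langle p,x\rangle=O(\log n)$;*

*(ii) for every metric $d$,*

$$\mathbb E\langle D_h,d\rangle\le\sum_ex(e)u(e)d(e)+\frac1\kappa\sum_Ax(A)u(A)y_d(A).$$

*Proof:* Put $Z=mU$ and $\pi(A)=Zp(A)/u(A)$. Use the lengths

$$\ell(e)=1+\frac{Zp(e)}{u(e)}+\sum_{A:\ e\in E(A)}\pi(A).$$

Their volume is $W\le2Z$. Take $h$ from section 5.3 and $\lambda$ from Lemma 5.3. Theorem 3.5(b) holds by Lemma 5.4(a).

Let $\Omega=\{e:\lambda(e)>Ku(e)\}$ be the set of overloaded edges, and put

$$\lambda^0(A)=\min\Big\{\sum_{e\in\Omega\cap E(A)}\lambda(e),\ \ 17K\,u(A)\Big\}.$$

We also compute numbers $\lambda^1(A)$ with

$$\mathbb ED^1(A)\le\lambda^1(A)\le\mathbb ED^1(A)+u(A)/\kappa.$$

Since $0\le D^1(A)\le16Ku(A)$, Hoeffding's inequality shows that $O(\kappa^2K^2\log N)$ samples of $h$ suffice for this. For one sample, all values $D^1(A)$ can be computed from the sums of $\beta_i$ and $\beta_i^0$ over the clusters $C$ and over the nonempty intersections $C\cap A$. Each level has at most $\kappa n$ such intersections, so a sample takes $\widetilde O(m)$ time.

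Define

$$x(e)=\frac{\lambda(e)}{u(e)}\,\mathbf 1[e\notin\Omega],\qquad x(A)=\kappa\,\frac{\lambda^0(A)+\lambda^1(A)}{u(A)}.$$

All these values lie in $[0,\omega]$.

**Proof of (i).** The edges contribute at most $Z^{-1}\sum_e\ell(e)\lambda(e)=O(\log n)$. For the cuts, the second moment bound of Lemma 5.3 gives

$$\sum_A\pi(A)\lambda^0(A)\le\sum_{e\in\Omega}\ell(e)\lambda(e)\le\frac1K\sum_e\frac{\ell(e)\lambda(e)^2}{u(e)}=O(W\Lambda^3/K).$$

Lemmas 5.3 and 5.4(b) give $\sum_A\pi(A)\,\mathbb ED^1(A)=O(W\Lambda/\kappa^2)$. Since $\Lambda=O(\kappa)$ and $K=4\kappa^4$,

$$\sum_Ap(A)x(A)\le1+\frac\kappa Z\cdot O\Big(\frac{W\Lambda^3}K+\frac{W\Lambda}{\kappa^2}\Big)=O(1).$$

**Proof of (ii).** Decompose the routing of $\mathbb ED^0$ from Lemma 5.3 into weighted paths. Consider one path $\gamma$, oriented from $v$ to $w$, and put

$$b_\gamma(A)=\sum_{e\in\gamma\cap\Omega}\nabla_e\mathbf 1_A.$$

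Let $\varphi=d(\cdot,w)$, so that $d(v,w)=\sum_{e\in\gamma}\nabla_e\varphi$. Outside $\Omega$, bound $\nabla_e\varphi$ by $d(e)$. On $\Omega$, expand $\varphi$ by Lemma 2.3(ii). This gives

$$d(v,w)\le\sum_{e\in\gamma\setminus\Omega}d(e)+\sum_Ay_d(A)\,|b_\gamma(A)|.\qquad(14)$$

We have two bounds on $b_\gamma(A)$. The first is immediate. The second holds because $\nabla_e\mathbf 1_A$ telescopes over the whole path:

$$|b_\gamma(A)|\le|\gamma\cap E(A)\cap\Omega|,\qquad|b_\gamma(A)|\le|\mathbf 1_A(v)-\mathbf 1_A(w)|+|(\gamma\cap E(A))\setminus\Omega|.$$

Sum these over the weighted paths. The first sum is at most $\sum_{e\in\Omega\cap E(A)}\lambda(e)$. The second is at most $\mathbb ED^0(A)+Ku(A)\le17Ku(A)$. So the weighted sum of $|b_\gamma(A)|$ is at most $\lambda^0(A)$, and (14) yields

$$\mathbb E\langle D^0,d\rangle\le\sum_{e\notin\Omega}\lambda(e)d(e)+\sum_A\lambda^0(A)y_d(A).$$

By (3), $\mathbb E\langle D^1,d\rangle\le\sum_A\lambda^1(A)y_d(A)$. Adding the two inequalities proves (ii). The paths are used only in this analysis. ∎

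*Proof of Theorem 3.5:* Let $m'=m+|\mathcal A|$, and give each of the $m'$ constraints weight $1$. Run $\nu=\lceil\omega\ln m'\rceil$ iterations. In each one, apply Lemma 5.5 to the normalized weights, and then multiply the weight of every constraint $j$ by $1+x(j)/\omega$. The total time is $\widetilde O(m)$, and all iterations succeed with high probability.

Let $\bar x$ be the average of the $\nu$ vectors $x$. By Lemma 5.5(i), the final total weight is at most $m'\exp(O(\log n)\,\nu/\omega)$. Since $1+z\ge2^z$ on $[0,1]$, constraint $j$ has final weight at least $2^{\nu\bar x(j)/\omega}$. It follows that $\bar x(j)=O(\log n)$ for every $j$.

Output the uniform mixture of the $\nu$ distributions. It satisfies (b). The numbers $y_d(A)$ are the same in every iteration, so Lemmas 5.5(ii) and 2.3(ii) give

$$\mathbb E\langle D_h,d\rangle\le O(\log n)\Big(\langle G,d\rangle+\frac1\kappa\sum_Au(A)y_d(A)\Big)=O(\log n)\langle G,d\rangle.\qquad∎$$

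## 6 Proofs of Theorems 3.2 and 3.3

Let $H$ be the hierarchy defined by heights $h$. We first compare its tree with the mixing demand.

**Lemma 6.1.** *For every metric $d$, one can choose a vertex $z(C)\in C$ for each node $C$ of $H$ so that*

$$\sum_{C\text{ not the root}}u(C)\,d\big(z(C),z(\mathrm{parent}(C))\big)\le2\langle D_h,d\rangle.$$

*Proof:* For $C$ at level $i\ge1$, choose $z(C)$ to minimize $\sum_{v\in C}\beta_i(v)d(v,z(C))$. Comparing with a random vertex drawn in proportion to $\beta_i$ shows that this minimum is at most the contribution of $C$ to $\langle D_h,d\rangle$.

Let $C'$ be a child of $C$. Every edge of $E(C')$ has height at least $2^{i-1}$, so $u(C')\le\beta_i(C')$. Therefore

$$u(C')\,d(z(C'),z(C))\le\sum_{v\in C'}\beta_i(v)\big(d(v,z(C'))+d(v,z(C))\big).$$

If $i=1$, then $d(v,z(C'))=0$. Otherwise $\beta_i\le\beta_{i-1}$. So the sum over all $C'$ charges each minimum at most twice. ∎

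### 6.1 Obtaining a Tree on the Original Vertices

We remove the internal nodes of $H$ at constant loss. Related constructions for distances and for flows appear in [8] and [7].

**Lemma 6.2.** *Given $h$, we can sample in $\widetilde O(m)$ time a tree $T$ on $V$ such that $G$ is embeddable into $T$, and $\mathbb E\langle T,d\rangle\le16\langle D_h,d\rangle$ for every metric $d$.*

*Proof:* For an internal node $X$, let $s(X)$ be the sum of $u(Y)$ over its current children $Y$. Process the internal nodes other than the root from the bottom up. If $s(X)\le2u(X)$, delete $X$ and attach its children to its parent, keeping their capacities. In the resulting tree $H'$, every internal node has $u(X)<s(X)/2$. For the root we take $u(V)=0$.

Next, each internal node $X$ of $H'$ independently picks one child $Y$, with probability $u(Y)/s(X)$. Following the picks from $X$ leads to a leaf $v_X$. For a leaf $X$, let $v_X$ be that leaf. Contracting all picked edges gives a tree $T$ on $V$. The capacity of each edge of $T$ equals the capacity in $G$ of the cut it defines. Hence $G$ is embeddable into $T$.

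Fix $d$. Give each edge of $H$ the length $d(z(C),z(\mathrm{parent}(C)))$ from Lemma 6.1. Each edge of $H'$ stands for a path of $H$ and receives that path's length. The edge above $X$ in $H$ is used by paths of total capacity $u(X)$ if $X$ was kept, and $s(X)\le2u(X)$ otherwise. So the volume $W'$ of $H'$ is at most $4\langle D_h,d\rangle$.

Distances between leaves of $H'$ dominate $d$. Each edge of $T$ joins $v_Y$ to $v_X$ for some child $Y$ of $X$, and has capacity $u(Y)$. Thus

$$\langle T,d\rangle\le W'+\sum_{X\text{ internal}}\big(u(X)+s(X)\big)\,\mathrm{dist}_{H'}(X,v_X).$$

Suppose that $Y$ lies below $X$, with nodes $X_1,\dots,X_q$ strictly between them. The path from $X$ to $v_X$ uses the edge above $Y$ with probability

$$\frac{u(Y)}{s(X)}\prod_{j=1}^q\frac{u(X_j)}{s(X_j)}\le2^{-q}\,\frac{u(Y)}{s(X)}.$$

As $u(X)+s(X)\le\frac32s(X)$, the expected coefficient of that edge's length in the sum over $X$ is at most $3u(Y)$. Hence $\mathbb E\langle T,d\rangle\le4W'$. ∎

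*Proof of Theorem 3.2:* Sample $h$ from Theorem 3.5 and apply Lemma 6.2. If the computation exceeds its time bound or fails to produce a tree, use an arbitrary star. In every case, give each tree edge the capacity in $G$ of the cut it defines. Then $G$ always embeds into the output.

Every such tree satisfies $\langle T,d\rangle\le nmU\langle G,d\rangle\le N^3\langle G,d\rangle$, because no distance exceeds $\langle G,d\rangle$. Make the failure probability and the sampling error sum to at most $N^{-3}$. Taking the expectation over all the randomness of the algorithm, we get

$$\mathbb E\langle T,d\rangle\le\big(O(\log n)+1\big)\langle G,d\rangle$$

for every metric $d$. Fact 2.1 completes the proof. ∎

### 6.2 Preserving All Cuts at Once

We use the matrix Hoeffding inequality [25]. Let $X_1,\dots,X_t$ be independent copies of a random symmetric $k\times k$ matrix $X$ with $0\preceq X\preceq RI$. Then $\frac1t\sum_jX_j\preceq\mathbb EX+\varepsilon I$, except with probability at most $k\exp(-t\varepsilon^2/(8R^2))$.

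*Proof of Theorem 3.3:* Sample $h_1,\dots,h_t$ independently from Theorem 3.5, and output their hierarchies. The sampling error only adds to the failure probability.

For vertices $v$ and $w$, define $q_{vw}\in\mathbb R^{\mathcal A}$ by $q_{vw}(A)=(\mathbf 1_A(v)-\mathbf 1_A(w))/\sqrt{u(A)}$. Let

$$X_h=\sum_{v,w}D_h(v,w)\,q_{vw}q_{vw}^\top\succeq0.$$

Each $q_{vw}$ has at most $2\kappa$ nonzero entries. By Cauchy–Schwarz and Theorem 3.5(b), every vector $a$ satisfies

$$a^\top X_ha\le2\kappa\sum_Aa_A^2\,\frac{D_h(A)}{u(A)}\le32\kappa K\,\|a\|_2^2.$$

So for $t=O(\kappa^4K^2\log N)$, with high probability,

$$\frac1t\sum_jX_{h_j}\preceq\mathbb EX_h+\frac1\kappa I.$$

Assume this holds, and let $S$ be any cut. Take the coefficients $\epsilon_A$ from Lemma 2.3(i), and put $a_A=\epsilon_A\sqrt{u(A)}$. Then $\langle a,q_{vw}\rangle=\mathbf 1_S(v)-\mathbf 1_S(w)$, so $a^\top X_ha=D_h(S)$. Also $\|a\|_2^2\le\kappa\,u(S)$.

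Apply Lemma 6.1 and Theorem 3.5(a) to the metric $d(v,w)=|\mathbf 1_S(v)-\mathbf 1_S(w)|$. We obtain

$$\frac1t\sum_ju_{H_j}(S)\le\frac2t\sum_jD_{h_j}(S)\le2\,\mathbb ED_h(S)+2u(S)=O(\log n)\,u(S).$$

The lower bound follows from (2). ∎

## A Appendix to section 2

### A.1 Proof of Lemma 2.3

Let $\alpha_0=O(\log^4n)$ be the quality in Theorem 2.2. Choose an integer $B=n^{O(1)}$ larger than both $m$ and $2\alpha_0$. For each $j\ge0$ with $B^j\le mU$, define capacities

$$u_j(e)=\min\big\{B^{j+2},\ B^{j-1}\lceil u(e)/B^{j-1}\rceil\big\}.$$

After scaling, these are integers in $[1,B^3]$. Apply Theorem 2.2 to each $u_j$, and let $\mathcal A$ list all the non-root clusters obtained. If necessary, repeat each call $O(\log N)$ times and include all the results, to make the failure probability inverse-polynomial in $N$. Each vertex lies in $\log^{O(1)}N$ listed cuts.

For (i), let $B^j\le u(S)<B^{j+1}$. Then $u_j(S)\le u(S)+mB^{j-1}\le2u(S)$. Equation (2), applied to a successful hierarchy for $u_j$, represents $\mathbf 1_S$ with coefficients $\epsilon_A(S)$ such that

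$$\sum_A|\epsilon_A(S)|\,u_j(A)\le2\alpha_0u(S)<B^{j+2}.$$

So no cut with a nonzero coefficient has a boundary edge whose capacity was truncated to $B^{j+2}$. For these cuts $u(A)\le u_j(A)$. This proves (i) with the factor $2\alpha_0$.

For (ii), we use the theorem of [5]: every metric on $n$ points is dominated by a random tree metric in which each pair has expected stretch $O(\log n)$. Hence some tree metric $d'\ge d$ has $\langle G,d'\rangle=O(\log n)\langle G,d\rangle$. Root this tree. For a tree edge $f$, let $w_f$ be its length and $S_f$ the set of vertices of $V$ below it.

A $1$-Lipschitz function $\varphi$ for $d$ is also $1$-Lipschitz for $d'$. It extends to a $1$-Lipschitz function on all tree nodes by $x\mapsto\min_v(\varphi(v)+d'(v,x))$. Therefore

$$\varphi=\text{const}+\sum_fa_f\mathbf 1_{S_f},\qquad|a_f|\le w_f.$$

Terms with $S_f\in\{\emptyset,V\}$ go into the constant. Expand the others by (i), and set $y_d(A)=\sum_fw_f|\epsilon_A(S_f)|$. The coefficient of $\mathbf 1_A$ then has absolute value at most $y_d(A)$, and

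$$\sum_Ay_d(A)u(A)\le2\alpha_0\sum_fw_fu(S_f)=2\alpha_0\langle G,d'\rangle=O(\log^5n)\langle G,d\rangle.$$

Take $\kappa$ to be at least $\log_2N$ and at least each of the poly-logarithmic factors above. ∎

## B Appendix to section 5

### B.1 Proof of Lemma 5.2

Identify the vertices with distinct binary strings of length $b=\lceil\log_2n\rceil$, and let $\mathrm{ham}$ denote Hamming distance. Put $\Xi=n/\eta$ and $\theta=8b(1+\ln\Xi)$. Note that $\eta\le1/4$.

A *trial* draws independent variables $\xi_x$, for $x\in V$, with $1/\xi_x$ uniform on $(0,1]$. For a vector $a\ge0$, let

$$\Psi_x(a)=\sum_{y\ne x}\big(2\,\mathrm{ham}(x,y)-1\big)a_y\xi_y.$$

On input $p$, the trial *returns* $x$ if $p_x\xi_x-\Psi_x(p)\ge\theta$. Such an $x$ accounts for more than half of $\sum_yp_y\xi_y$, so there is at most one. We use one infinite sequence of independent trials for all inputs, and let $\chi(p)$ be the first vertex returned on $p$.

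**Marginals.** Some $\xi_y$ exceeds $\Xi$ with probability at most $\eta$, and $\mathbb E\min\{\xi_y,\Xi\}=1+\ln\Xi$. Hence

$$\mathbb E\min\{1,\Psi_x(a)/\theta\}\le\eta+\|a\|_1/4.\qquad(15)$$

Given all the variables other than $\xi_x$, a trial returns $x$ with probability $p_x/(\theta+\Psi_x(p))$. Since $\theta/(\theta+\Psi)\ge1-\min\{1,\Psi/\theta\}$, equation (15) shows that the unconditional probability lies in $[p_x/(2\theta),\,p_x/\theta]$. So a trial returns some vertex with probability at least $1/(2\theta)$, and $\Pr[\chi(p)=x]\le2p_x$.

**Disagreement.** Given the other variables, the events that $x$ is returned on $p$ and on $q$ are nested. The probability that exactly one of them occurs is therefore

$$\mathbb E\left|\frac{p_x}{\theta+\Psi_x(p)}-\frac{q_x}{\theta+\Psi_x(q)}\right|\le\frac{|p_x-q_x|}\theta+\frac{q_x}\theta\,\mathbb E\min\Big\{1,\frac{\Psi_x(|p-q|)}\theta\Big\}.$$

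Sum over $x$ and use (15). A trial behaves differently on $p$ and $q$ with probability at most $(\frac54\|p-q\|_1+\eta)/\theta$.

If $\chi(p)\ne\chi(q)$, then the first trial that returns a vertex on at least one of the two inputs behaves differently on them. Dividing the bound above by $1/(2\theta)$ gives the second inequality of the lemma.

**Implementation.** With high probability, $O(\theta\log N)$ trials suffice for all $n$ rows of $P_i$, and all their variables $\xi_y$ are at most $N^{O(1)}$. For one trial, a bit position $j$, and $s\in\{0,1\}$, let

$$Y_{j,s}(p)=\sum_{y:\ y_j=s}p_y\xi_y.$$

One multiplication by $P_i$ computes this number for all rows $p$, to any inverse-polynomial error $\zeta$. The test value is

$$p_x\xi_x-\Psi_x(p)=Y_{1,0}+Y_{1,1}-2\sum_jY_{j,1-x_j}.$$

If the exact trial returns $x$, then $Y_{j,x_j}-Y_{j,1-x_j}\ge\theta$ for every $j$. So we read off the only candidate bit by bit from the computed values, and test it if it names a vertex.

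The computed test value has error at most $\zeta'=(2b+2)\zeta\le1$. The outcome can thus be wrong only if, for some $x$, the exact test value is within $\zeta'$ of $\theta$. Conditioning as before, this has probability at most

$$\sum_xp_x\Big(\frac1{\theta-\zeta'}-\frac1{\theta+\zeta'}\Big)\le\zeta'.$$

For small enough $\zeta$, a union bound over rows and trials shows that all computed labels equal the exact ones with high probability. We use $O(b\theta\log N)$ multiplications by $P_i$, for a total time of $\widetilde O(m)$. ∎
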